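\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\aug}{\widehat{\mathcal T}}
\newcommand{\DM}{\overline{\mathcal M}_{g,n}}
\newcommand{\X}{\mathcal X}
\newcommand{\St}{\mathcal S}
\newcommand{\Col}{\mathcal C}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\w}{\mathbf w}
\newcommand{\n}{\mathbf n}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\e}{\mathsf e}
\newcommand{\rr}{\mathsf r}
\newcommand{\Z}{\mathbb Z}
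\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\title[Uniformizing the Deligne-Mumford compactification]{A nonpositively curved uniformization of the Deligne-Mumford compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hubbard and Koch built the analytic structure of the Deligne-Mumford compactification $\DM$ from local charts, which are quotients of open subsets of augmented Teichm\"uller space by groups of Dehn twists. We replace these by one global chart. There is an absolute constant $N_0$ such that, for all $g,n$ and all $N\ge N_0$, the quotient of the entire augmented Teichm\"uller space by the group generated by the $N$th powers of Dehn twists is a contractible complex manifold with a complete CAT(0) metric. The space $\DM$ is the quotient of this manifold by a properly discontinuous group of biholomorphic isometries.
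\end{abstract}

\tableofcontents

\section*{Introduction}

Let $S$ be a closed oriented surface of genus $g$ and $Z\subset S$ a set of $n$ points, with $3g-3+n>0$. Write $\T$ for the Teichm\"uller space of $(S,Z)$ and $\aug$ for the augmented Teichm\"uller space, which has one stratum $\St_\Gamma$ for each multicurve $\Gamma$. Let $\Mod$ be the pure mapping class group. For $(g,n)=(1,1)$ or $(2,0)$ we divide it by the hyperelliptic involution, so that it acts effectively. A \emph{curve} is an isotopy class of essential nonperipheral simple closed curves on $S-Z$, and $T_\gamma$ is the Dehn twist about the curve $\gamma$.

J.~Hubbard and S.~Koch \cite{HK} gave $\aug/\Mod$ an analytic structure, and proved that the result is the coarse moduli space $\DM$ of stable curves. Their charts are the complex manifolds $\mathcal Q_\Gamma=U_\Gamma/\Delta_\Gamma$, where $U_\Gamma=\bigcup_{\Gamma'\subseteq\Gamma}\St_{\Gamma'}$ and $\Delta_\Gamma$ is generated by the twists about $\Gamma$. No one of these charts reaches all of $\DM$ in general. The moduli space of smooth curves, by contrast, is uniformized by the single manifold $\T$, which is contractible and negatively curved. We ask whether $\DM$ has a uniformization of that kind. It does, once we allow ramification along the boundary.

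\subsection*{A global chart}
Let $\n$ assign a positive integer to each curve, and let $G_\n\subset\Mod$ be generated by all the powers $T_\gamma^{\n(\gamma)}$. Call $\n$ \emph{admissible} if it is $G_\n$-invariant. The main example is a constant $N$; we then write $G_N$.

\begin{introtheorem}
There is a constant $N_0$, independent of $g$ and $n$, such that the following holds for every admissible $\n\ge N_0$.
\begin{enumerate}
\item The stabilizer in $G_\n$ of a point of $\St_\Gamma$ is generated by the $T_\gamma^{\n(\gamma)}$, $\gamma\in\Gamma$.
\item The space $\X_\n:=\aug/G_\n$ is a complex manifold, in which $\T/G_\n$ is the complement of a divisor with normal crossings.
\item The topology of $\X_\n$ comes from a complete $\mathrm{CAT}(0)$ metric. In particular $\X_\n$ is contractible.
\item If $\n$ is $\Mod$-invariant, then $\Mod/G_\n$ acts on $\X_\n$ properly discontinuously and cocompactly by biholomorphic isometries. The quotient analytic space is $\DM$.
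\end{enumerate}
\end{introtheorem}

\begin{introcorollary}
Let $N\ge N_0$.
\begin{enumerate}
\item $\Mod/G_N$ is a $\mathrm{CAT}(0)$ group, and $H^*(\Mod/G_N,\Q)\cong H^*(\DM,\Q)$.
\item If $(g,n)\ne(1,1),(2,0)$, then $\DM$ is the quotient of an aspherical smooth projective variety by a finite group.
\item The group $G_N$ is presented by one generator $t_\gamma=T_\gamma^N$ for each curve, with the relations $t_\alpha t_\beta t_\alpha^{-1}=t_{T_\alpha^N(\beta)}$.
\end{enumerate}
\end{introcorollary}

\begin{remark}
A lower bound on $\n$ is necessary: for $g\ge1$ and $N\le5$ the space $\aug/G_N$ is not contractible (Proposition \ref{small}). We have not computed $N_0$, and the range $6\le N<N_0$ remains open. Our metric is not constructed to be K\"ahler, and we do not know whether a K\"ahler metric of nonpositive curvature exists.
\end{remark}

\subsection*{Outline}
The Weil-Petersson metric makes $\aug$ a CAT(0) space. In any quotient $\X_\n$, however, it has cone angle zero along the boundary. We open this angle by subtracting from the metric a multiple of $d\ell_\alpha^2$ for each short geodesic $\alpha$. Section \ref{WP} collects the formulas we need, and Section \ref{collars} contains estimates in collars. The argument then has three parts.
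\begin{itemize}
\item The new metric has nonpositive curvature on $\T$ (Sections \ref{ineq} and \ref{metric}). The Gauss equation reduces this to an inequality for the Green's function of $\Delta-2$.
\item Its completion is $\aug$, and is CAT(0) (Section \ref{completion}).
\item A short geodesic that misses a boundary divisor winds around it a bounded number of times (Section \ref{winding}). Small triangles in the quotient therefore lift to $\aug$.
\end{itemize}
The theorem is proved in Section \ref{main}, and the corollary in Section \ref{consequences}.

\subsection*{Quotients of $\aug$: earlier work}
V.~Hinich and A.~Vaintrob \cite{HV} put complex orbifold structures on the quotients of $\aug$ by subgroups of finite index. E.~Looijenga \cite{Lo} showed that $\overline{\mathcal M}_g$ is a finite quotient of a smooth projective variety. The closest work is that of P.~Eyssidieux and L.~Funar. For $\Mod$-invariant $\n$ they constructed an orbifold structure on $\DM$ with fundamental group $\Mod/G_\n$ \cite{EF1}; our $\X_\n$ is its universal cover. Using quantum representations, they proved that this orbifold is finitely covered by a manifold for odd $N\ge5$, and that its universal cover is Stein for $g\ge2$ and odd $N\ge7$. They have analogous results at even levels, and they showed that $H^2(\Mod/G_N,\R)\neq0$ for $g\geq 2$ and sufficiently divisible $N$ \cite{EF1,EF2}. To our knowledge, contractibility and nonpositive curvature were known only in special cases of low dimension, such as the branched covers of $\overline{\mathcal M}_{0,5}$ studied by Hirzebruch, Zheng \cite{Zh} and Panov \cite{Pa}.

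Part (3) of the corollary was asked for by N.~Ivanov \cite{Iv}, and was obtained by F.~Dahmani \cite{Da} for multiples of an integer that depends on the surface. For such exponents, $\Mod/G_N$ is known to be acylindrically and hierarchically hyperbolic \cite{DHS,BHMS}. The group $\Mod$ itself is not CAT(0) when $g\ge3$ \cite{KL}.

Our strategy is modeled on the Gromov-Thurston $2\pi$ theorem \cite{BlHo} and on the CAT(0) fillings of Fujiwara and Manning \cite{FM}. Splitting a differential on a collar into its rotation-invariant and oscillating parts is a technique of S.~Wolpert \cite{W08}. The charts of \cite{HK} are an input to our proof.

\section{The Weil-Petersson metric}\label{WP}

\subsection{The completion}\label{facts}
A tangent vector to $\T$ at a hyperbolic surface $X$ is a harmonic Beltrami differential. We normalize the Weil-Petersson metric as $\w(u,v)=\langle u,v\rangle=\operatorname{Re}\int_Xu\bar v\,dA$, and write $d$ for its distance. It is K\"ahler. We use the following standard facts \cite{Ma,W87,W03,W08,HK}.

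The completion of $(\T,d)$ is $\aug$. It is a CAT(0) space, $\T$ is convex in it, and $\aug/\Mod$ is compact. For $o\in\T$ the function $d(o,\cdot)^2$ is smooth on $\T$. Each length function $\ell_\beta$ is convex on $\T$, and $|\nabla\ell_\beta|$ is bounded where $\ell_\beta$ is bounded. It extends continuously to a map $\aug\to[0,\infty]$, which is infinite on $\St_\Gamma$ exactly when $\beta$ crosses $\Gamma$. We put $F_\gamma=\{\ell_\gamma=0\}$; this set is fixed pointwise by $T_\gamma$.

Let $\xi\in\St_\Gamma$. Its orbit under $\Mod$ is discrete, and $\Delta_\Gamma$ has finite index in its stabilizer. Neighborhoods of $\xi$ are defined by Fenchel-Nielsen coordinates, with no condition on the twists about $\Gamma$. Equivalently, they are defined by the lengths of finitely many curves that do not cross $\Gamma$. By \cite{HK}, $\mathcal Q_\Gamma$ has holomorphic coordinates $(\mathbf u,(t_\gamma)_{\gamma\in\Gamma})$ near the image of $\xi$. In them $F_\gamma$ is given by $t_\gamma=0$, and a loop around this divisor represents $T_\gamma^{\pm1}$.

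\subsection{Curvature}
Let $D=-2(\Delta-2)^{-1}$. Then $D1=1$. The kernel $\mathcal G(p,p')$ of $D$ is the sum, over the lifts of $p'$ to the hyperbolic plane, of $\pi^{-1}Q_1(\cosh r)$. Here $r$ is the distance to a fixed lift of $p$, and $Q_1(t)=\frac t2\log\frac{t+1}{t-1}-1\ge 1/(3t^2)$. We also apply $D$ to measures.

Fix tangent vectors $u,v$. For real quadratic forms $E,E'$ set
\[
E\wedge E'=\tfrac12\bigl(E(u,u)E'(v,v)+E(v,v)E'(u,u)\bigr)-E(u,v)E'(u,v).
\]
Thus $E\wedge E$ is a determinant, and vanishes if $E$ has rank one. If $E,E'\ge0$, then $E\wedge E'\ge0$. It follows that
\begin{equation}\label{wedge}
\pm E\le\bar E,\ \ \pm E'\le\bar E'\quad\Longrightarrow\quad|E\wedge E'|\le\bar E\wedge\bar E'.
\end{equation}
Each $p\in X$ defines the quadratic form $q_p(\mu)=|\mu(p)|^2$. With $\omega=\operatorname{Im}(u\bar v)$, the Tromba-Wolpert formula \cite{Tr,W86} reads
\begin{equation}\label{TW}
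-\Rm(u,v,v,u)=\iint\mathcal G(p,p')\,q_p\wedge q_{p'}\,dA\,dA+3\int\omega\,D\omega\,dA.
\end{equation}
For orthonormal $u,v$, the number $\Rm(u,v,v,u)$ is the sectional curvature.

\subsection{Lengths}
Let $\alpha$ be a simple closed geodesic of length $\ell=\ell_\alpha$, with arclength measure $ds_\alpha$. Its annular cover has the coordinate $z=s+i\theta$, where $s\in\R/\ell\Z$ and $|\theta|<\pi/2$, and the metric $|dz|^2/\cos^2\theta$. There a tangent vector has the form
\[
\mu=\cos^2\theta\ \overline{\textstyle\sum_kb_ke^{2\pi ikz/\ell}}.
\]
Write $\bar b_0=a_\alpha(\mu)=x_\alpha(\mu)+iy_\alpha(\mu)$. We drop the index $\alpha$ when only one geodesic is involved.

The rotation-invariant solutions of $\Delta f=2f$ are spanned by $\tan\theta$ and $\psi_0=1+\theta\tan\theta$. If $D_0$ denotes the operator $D$ of the annular cover, then
\[
D_0(ds_\alpha)=\psi:=\tfrac2\pi\psi_0-|\tan\theta|,\qquad D_0(\cos^4\theta)=\tfrac12\cos^2\theta.
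\]
The function $\psi$ decreases with $|\theta|$ and is comparable to $\cos^2\theta$. By the symmetry of $D_0$ we have $\int\psi\cos^4\theta\,dA=\ell/2$. Let $\Psi_\alpha=D(ds_\alpha)$; it is the sum of $\psi$ over the fibers of the annular cover.

The first variation of length is $d\ell=\int_\alpha\operatorname{Re}\mu\,ds=\ell x$. Wolf's formula \cite[Theorem 1.1]{Wf} (see \S6 there for cusps) gives the second variation:
\[
\Hess\ell(\mu)=\int_\alpha D(|\mu|^2)\,ds+\int_\alpha\operatorname{Im}\mu\,(1-\partial_s^2)^{-1}\operatorname{Im}\mu\,ds .
\]
Separating the constant Fourier mode in the last integral, we obtain
\begin{equation}\label{hess}
\Hess\ell=\int_X\Psi_\alpha\,q\,dA+\ell y^2+R_\alpha,\qquad 0\le R_\alpha(\mu)\le\int_\alpha|\mu-a|^2ds.
\end{equation}
By Wolpert's duality \cite{W82}, the vector field $V_\alpha=\frac12\ell_\alpha\,i\nabla\ell_\alpha$ generates the twist flow whose time-one map is $T_\alpha^{\pm1}$. It annihilates $\ell_\beta$ whenever $\beta$ does not cross $\alpha$.

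The next lemma is a form of Riera's formula \cite{Ri}.

\begin{lemma}\label{riera}
If the curves $\alpha,\beta$ are equal or disjoint, then
\[
\A_{\alpha\beta}:=\langle\nabla\ell_\alpha,\nabla\ell_\beta\rangle=\int_\beta\Psi_\alpha\,ds.
\]
\end{lemma}

\begin{proof}
Unfolding shows that $\nabla\ell_\alpha$ is the sum of $\frac2\pi\cos^2\theta\,d\bar z/dz$ over the fibers of the annular cover. Consider a geodesic in that cover which misses the core, and let $\vartheta$ be its angle with $\partial/\partial s$. Along it $(\tan\theta)''=\tan\theta$ and $\psi_0''=\psi_0-\cos^2\theta\cos2\vartheta$. Hence
\[
\psi''=\psi-\tfrac2\pi\cos^2\theta\cos2\vartheta .
\]
This also holds along the core. Integrate over the preimage of $\beta$. The left side contributes $0$, and the terms on the right give $\int_\beta\Psi_\alpha\,ds$ and $d\ell_\beta(\nabla\ell_\alpha)$.
\end{proof}

The same series shows that the Beltrami differential $\nabla\ell_\alpha$ is bounded pointwise by a constant times $\Psi_\alpha$.

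\section{Collars}\label{collars}

From now on $C$ denotes a positive absolute constant, whose value may change. We fix an absolute constant $\epsilon>0$, small compared with the finitely many constants $C$ that occur. A closed geodesic is \emph{short} if its length is less than $\epsilon$. For a short $\alpha$ put
\[
\Col_\alpha=\{\cos\theta>\ell\},\qquad I_\alpha=\{\cos\theta>\sqrt\ell\},\qquad J_\alpha=\{\ell<\cos\theta<2\ell\}.
\]
By the collar theorem, the $\Col_\alpha$ embed disjointly in $X$ and have area at most $2$. They miss every simple closed geodesic disjoint from $\alpha$. Set
\[
\Psi_\alpha^*=\Psi_\alpha-\psi1_{\Col_\alpha}\ge0,\qquad\A^*_{\alpha\beta}=\int_\beta\Psi^*_\alpha\,ds,\qquad O_\alpha=\int_{J_\alpha}q\,dA.
\]
Thus $\A^*_{\alpha\beta}=\A_{\alpha\beta}$ for $\alpha\ne\beta$, and $\A_{\alpha\alpha}=\frac2\pi\ell_\alpha+\A^*_{\alpha\alpha}$.

\subsection{Mean values}
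Let $\sigma$ be a positive measure on $\Col_\alpha$, invariant under rotations and under $\theta\mapsto-\theta$. Put $M(\sigma)=\ell^{-1}\int\psi_0\,d\sigma$. Averaging over circles gives
\begin{equation}\label{mean}
\int f\,d\sigma=M(\sigma)\int_\alpha f\,ds\qquad\text{if }\Delta f=2f\text{ on }\Col_\alpha .
\end{equation}
On measures with these symmetries, $D_0$ has the kernel $\ell^{-1}\psi_0(\theta_-)\psi(\theta_+)$, where $\theta_-\le\theta_+$ are the two values of $|\theta|$. So $D_0\sigma\le M(\sigma)\psi$, with equality outside any collar that carries $\sigma$. Summing over fibers,
\begin{equation}\label{sweep}
D\sigma=M(\sigma)\Psi_\alpha^*+1_{\Col_\alpha}D_0\sigma\le M(\sigma)\Psi_\alpha ,
\end{equation}
with equality in the same range.

\begin{lemma}\label{green}
Let $\alpha$ be short.
\begin{enumerate}
\item $\Psi_\alpha^*\le C\ell_\alpha^2$ on $X$.
\item $\sum_{\beta\ \mathrm{short}}\A^*_{\alpha\beta}\,\ell_\beta^{-2}\le C\ell_\alpha^2$. In particular $\A^*_{\alpha\alpha}\le C\ell_\alpha^4$.
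\item $\mathcal G(p,\cdot)\ge\ell_\alpha^2\Psi_\alpha/C$ for $p\in J_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $M(1_{\Col_\beta}dA)\ge\ell_\beta^{-2}/C$. Since $D1=1$, \eqref{sweep} gives $\sum_\beta\ell_\beta^{-2}\Psi^*_\beta\le C$, which proves (1). Integrating this inequality over $\Col_\alpha$ and using \eqref{mean} proves (2).

For (3), work in the hyperbolic plane with a lift $p'$ of an arbitrary point. A lift of $\alpha$ at distance $r$ from $p'$ contributes at most $Ce^{-2r}$ to $\Psi_\alpha$. Its collar contains a lift of $p$ within distance $r+\ell+\log(2/\ell)$ of $p'$, and this contributes at least $\ell^2e^{-2r}/C$ to $\mathcal G$. Different lifts of $\alpha$ give different lifts of $p$.
\end{proof}

\subsection{Fourier series}

\begin{lemma}\label{fourier}
Let $\alpha$ be short.
\begin{enumerate}
\item $|a|^2\le\ell^{-4}O$ and $R\le\ell^{20}O$. On $I_\alpha$,
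\[
\bigl|u\bar v-a(u)\overline{a(v)}\cos^4\theta\bigr|\le\ell^{20}\sqrt{O(u)O(v)}.
\]
\item $\int_{\Col_\alpha}\psi\,q\,dA\ge(\frac\ell2-C\ell^6)|a|^2+\ell^2O/C$.
\item $\bigl|\int_X\Psi_\alpha q\,dA-\frac\ell2|a|^2\bigr|\le C\ell^2\,\w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_J=\arccos2\ell$ and $\mu^\circ=\mu-a\cos^2\theta$. Each component of $J_\alpha$ has $\theta$-width at least $\ell$, so Parseval's identity gives
\[
O(\mu)\ge\ell^4\sum_k|b_k|^2e^{4\pi|k|\theta_J/\ell}.
\]
This bounds $|a|$. On $I_\alpha$ we have $|\theta|\le\theta_J-\sqrt\ell/2$, and hence
\[
|\mu^\circ|\le\ell^{-2}\sqrt{O(\mu)}\sum_{k\ne0}e^{-\pi|k|/\sqrt\ell}\le\ell^{25}\sqrt{O(\mu)}.
\]
Part (1) follows.

The summands $a\cos^2\theta$ and $\mu^\circ$ are orthogonal on each circle. So the region $\{\cos\theta>2\ell\}$ contributes at least $(\frac\ell2-C\ell^6)|a|^2$ to the integral in (2), and $J_\alpha$ contributes at least $\ell^2O/C$.

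Orthogonality also gives $\ell|a|^2\le C\w$, so (2) implies the lower bound in (3). For the upper bound, Lemma \ref{green}(1) reduces us to showing that $\int_{\Col_\alpha}\psi|\mu^\circ|^2dA\le C\ell^2O(\mu)$. On $J_\alpha$ we have $\psi\le C\ell^2$. On $\{|\theta|\le\theta_J\}$ we have $\cos\theta\le2\ell+\theta_J-|\theta|$, so the integral over this region is at most
\[
C\ell\sum_{k\ne0}|b_k|^2\int_0^{\theta_J}\cos^4\theta\,e^{4\pi|k|\theta/\ell}d\theta\le C\ell^6\sum_k|b_k|^2e^{4\pi|k|\theta_J/\ell}\le C\ell^2O(\mu).\qedhere
\]
\end{proof}

In particular $\Hess\ell_\alpha\le C\w$ for short $\alpha$.

\subsection{The principal part}
For short $\alpha$, put
\[
\sigma_\alpha=1_{I_\alpha}\cos^4\theta\,dA,\qquad m_\alpha=\frac\pi2-\sqrt{\ell_\alpha},\qquad\e_\alpha=m_\alpha x_\alpha^2 .
\]
Since $\int_{-\pi/2}^{\pi/2}\psi_0\cos^2\theta\,d\theta=3\pi/4$, the number $M(\sigma_\alpha)$ is close to $3\pi/4$. Therefore
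\begin{equation}\label{Y}
Y_\alpha:=M(\sigma_\alpha)|a_\alpha|^2-\e_\alpha\ge\tfrac12|a_\alpha|^2 .
\end{equation}
By Lemma \ref{fourier}(1), we have an identity of measures with values in quadratic forms,
\[
1_{I_\alpha}q\,dA=|a_\alpha|^2\sigma_\alpha+\rr_\alpha,\qquad\pm\rr_\alpha\le\bar\rr_\alpha:=\ell_\alpha^{20}O_\alpha1_{I_\alpha}dA .
\]
Now $M(1_{I_\alpha}dA)\le C/\ell_\alpha$. So \eqref{sweep} and Lemma \ref{green}(3) give
\begin{equation}\label{absorb}
D\bar\rr_\alpha\le C\ell_\alpha^{19}O_\alpha\Psi_\alpha\le\epsilon\,D(1_{J_\alpha}q\,dA).
\end{equation}

\begin{lemma}\label{hesslower}
Let $\beta$ be a curve, and let $\mathcal A$ be a set of short curves, distinct from and disjoint from $\beta$. Then
\[
\Hess\ell_\beta-\sum_{\alpha\in\mathcal A}\A_{\alpha\beta}\e_\alpha\ge0 .
\]
If $\beta$ is short, this form is at least $(\frac12\ell_\beta-C\ell_\beta^4)x_\beta^2+\ell_\beta y_\beta^2+\ell_\beta^2O_\beta/C$.
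\end{lemma}

\begin{proof}
By \eqref{sweep} and \eqref{absorb}, we have $D(1_{\Col_\alpha}q\,dA)\ge M(\sigma_\alpha)|a_\alpha|^2\Psi_\alpha\ge\e_\alpha\Psi_\alpha$ outside $I_\alpha$. Integrating over $\beta$ gives $\int_{\Col_\alpha}\Psi_\beta\,q\,dA\ge\A_{\alpha\beta}\e_\alpha$. Insert this in \eqref{hess}. If $\beta$ is short, also use Lemma \ref{fourier}(2) on $\Col_\beta$.
\end{proof}

\section{An inequality for the curvature}\label{ineq}

\begin{proposition}\label{key}
For every set $\mathcal A$ of short curves and all tangent vectors $u,v$,
\[
-\Rm(u,v,v,u)-2\sum_{\alpha\in\mathcal A}\Hess\ell_\alpha\wedge\e_\alpha+\sum_{\alpha,\beta\in\mathcal A}\A_{\alpha\beta}\,\e_\alpha\wedge\e_\beta\ \ge0 .
\]
\end{proposition}

\begin{proof}
For measures $\nu,\nu'$ with values in quadratic forms, write $[\nu,\nu']=\int D\nu\wedge d\nu'$. This pairing is symmetric. If $\nu'\ge0$, it is monotone in $D\nu$. All sums below are over $\mathcal A$. Put
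\[
\tilde q=q\,dA-\sum\e_\alpha\,ds_\alpha,\qquad\Omega_\alpha=\operatorname{Im}\bigl(a_\alpha(u)\overline{a_\alpha(v)}\bigr).
\]
Then $x_\alpha^2\wedge y_\alpha^2=\frac12\Omega_\alpha^2$ and $|a_\alpha|^2\wedge|a_\alpha|^2=\Omega_\alpha^2$. By \eqref{TW}, \eqref{hess} and Lemma \ref{riera}, the quantity to be estimated equals
\begin{equation}\label{target}
[\tilde q,\tilde q]+3\int\omega\,D\omega\,dA-\sum m_\alpha\ell_\alpha\Omega_\alpha^2-2\sum R_\alpha\wedge\e_\alpha .
\end{equation}

\noindent{\bf Step 1. A test function.}
Since $D^{-1}=1-\Delta/2$ is positive, we have
\[
\int fDf\ge2\int f\chi-\int\bigl(\chi^2+\tfrac12|\nabla\chi|^2\bigr)
\]
for every compactly supported Lipschitz function $\chi$. The same holds for $D_0$. The function $\chi_\alpha=\frac12\max(\cos^2\theta-\ell,0)$ is supported in the closure of $I_\alpha$, and direct integration gives
\[
\int\chi_\alpha\,d\sigma_\alpha\ge\Bigl(\frac{3\pi}{16}-C\ell\Bigr)\ell,\qquad\int\bigl(\chi_\alpha^2+\tfrac12|\nabla\chi_\alpha|^2\bigr)dA\le\frac{3\pi}{16}\ell .
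\]
Hence
\begin{equation}\label{self}
\int D_0\sigma_\alpha\,d\sigma_\alpha\ge\Bigl(\frac{3\pi}{16}-C\ell_\alpha\Bigr)\ell_\alpha .
\end{equation}
Apply Lemma \ref{fourier}(1) to an $O_\alpha$-orthogonal basis of the plane spanned by $u,v$. This gives $|\omega-\Omega_\alpha\cos^4\theta|\le\ell^{20}\sqrt{O\wedge O}$ on $I_\alpha$, and $|\Omega_\alpha|\le\ell^{-4}\sqrt{O\wedge O}$. With $\chi=\sum\Omega_\alpha\chi_\alpha$ we obtain
\begin{equation}\label{omega}
\int\omega\,D\omega\,dA\ge\sum\Bigl(\frac{3\pi}{16}-C\ell_\alpha\Bigr)\ell_\alpha\Omega_\alpha^2-\sum\ell_\alpha^{15}\,O_\alpha\wedge O_\alpha .
\end{equation}

\noindent{\bf Step 2. The term $[\tilde q,\tilde q]$.}
Let $q_0$ be the restriction of $q\,dA$ to $X-\bigcup I_\alpha$, and put
\[
\nu_\alpha=|a_\alpha|^2\sigma_\alpha-\e_\alpha ds_\alpha,\qquad\nu=q_0+\sum\nu_\alpha,\qquad\rr=\sum\rr_\alpha .
\]
Then $\tilde q=\nu+\rr$. Outside $I_\alpha$ we have $D\nu_\alpha=Y_\alpha\Psi_\alpha$, by \eqref{sweep}. Together with \eqref{mean} and \eqref{Y}, this shows that
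\[
[q_0,\nu_\alpha]=[q_0,Y_\alpha ds_\alpha]\ge0,\qquad[\nu_\alpha,\nu_\beta]=\A_{\alpha\beta}\,Y_\alpha\wedge Y_\beta\ge0\quad(\alpha\ne\beta).
\]
For the diagonal terms, \eqref{self} and $\int\psi\,d\sigma_\alpha\le\ell_\alpha/2$ give
\begin{align*}
[\nu_\alpha,\nu_\alpha]&=\A^*_{\alpha\alpha}Y_\alpha\wedge Y_\alpha+\Omega_\alpha^2\int D_0\sigma_\alpha\,d\sigma_\alpha-m_\alpha\Omega_\alpha^2\int\psi\,d\sigma_\alpha\\
&\ge\Bigl(\frac{3\pi}{16}-\frac{m_\alpha}2-C\ell_\alpha\Bigr)\ell_\alpha\Omega_\alpha^2 .
\end{align*}
To bound the terms involving $\rr$, set $\bar\nu=q_0+\sum|a_\alpha|^2(\sigma_\alpha+2\,ds_\alpha)$. Then $\pm\nu\le\bar\nu$ and $D\bar\nu\le Dq_0+C\sum Y_\alpha\Psi_\alpha$. Also $\sum D\bar\rr_\alpha\le\epsilon Dq_0$ by \eqref{absorb}. So \eqref{wedge} gives
\[
\bigl|2[\rr,\nu]+[\rr,\rr]\bigr|\le C\epsilon\Bigl([q_0,q_0]+\sum[q_0,Y_\alpha ds_\alpha]\Bigr).
\]
This error is absorbed by the nonnegative terms of $[\nu,\nu]$, and we conclude that
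\begin{equation}\label{qq}
[\tilde q,\tilde q]\ge\frac12[q_0,q_0]+\sum\Bigl(\frac{3\pi}{16}-\frac{m_\alpha}2-C\ell_\alpha\Bigr)\ell_\alpha\Omega_\alpha^2 .
\end{equation}

\noindent{\bf Step 3. The sum.}
Lemma \ref{green}(3) gives $\mathcal G\ge\ell_\alpha^4/C$ on $J_\alpha\times J_\alpha$, so $[q_0,q_0]\ge\sum\ell_\alpha^4\,O_\alpha\wedge O_\alpha/C$. Lemma \ref{fourier}(1) gives $2R_\alpha\wedge\e_\alpha\le\ell_\alpha^{15}O_\alpha\wedge O_\alpha$. By \eqref{omega} and \eqref{qq}, the quantity \eqref{target} is therefore at least
\[
\sum\Bigl(\frac{3\pi}4-\frac{3m_\alpha}2-C\ell_\alpha\Bigr)\ell_\alpha\Omega_\alpha^2=\sum\Bigl(\frac32\sqrt{\ell_\alpha}-C\ell_\alpha\Bigr)\ell_\alpha\Omega_\alpha^2\ge0 .\qedhere
\]
\end{proof}

\section{The modified metrics}\label{metric}

\begin{definition}
A \emph{profile} is a smooth function $j:(0,\infty)\to(0,1]$ that equals $1$ on $[\epsilon,\infty)$ and satisfies
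\[
j(\ell)\ge(\ell/\epsilon)^2,\qquad\ell j'(\ell)\le2(1-\sqrt\ell)\,j(\ell)\qquad\text{for }\ell\le\epsilon .
\]
It defines a smooth $\Mod$-invariant tensor on $\T$,
\[
\w_j=\w-\sum_\alpha\bigl(1-j(\ell_\alpha)\bigr)\frac\pi{2\ell_\alpha}\,d\ell_\alpha^2 ,
\]
where the sum is over all curves. A curve $\alpha$ is \emph{active} at a point if $j(\ell_\alpha)<1$ there.
\end{definition}

\begin{example}
With $r=\sqrt{2\pi\ell}$, the Weil-Petersson metric transverse to a boundary divisor is close to $dr^2+r^6d\varphi^2$. The modified metric is close to $j\,dr^2+r^6d\varphi^2$. This model has nonpositive curvature exactly when $\ell j'\le2j$. If $j$ is comparable to $\ell^2$, the cusp becomes a cone.
\end{example}

We need the following profiles. Choose a smooth concave function $f:[0,\infty)\to[0,1]$ with $f(t)=2t$ near $0$ and $f=1$ on $[1,\infty)$. For $\ell\le\epsilon$ put
\[
j_0(\ell)=f\bigl((\ell/\epsilon)^2e^{4\sqrt\epsilon-4\sqrt\ell}\bigr).
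\]
Since $tf'(t)\le f(t)$, this defines a profile, and $j_0\le4(\ell/\epsilon)^2$. Next choose a smooth nondecreasing $\chi$ with $\chi=0$ on $(0,\frac12]$ and $\chi=1$ on $[1,\infty)$. For small $\delta>0$ put
\[
j_\delta(\ell)=1-\bigl(1-j_0(\ell)\bigr)\chi(\ell/\delta).
\]
This is a profile, because $j_\delta\ge j_0$ and $j_\delta'\le j_0'$. It equals $j_0$ for $\ell\ge\delta$, and $1$ for $\ell\le\delta/2$. We abbreviate $\w_{j_\delta}$ to $\w_\delta$ for $\delta\ge0$.

\begin{proposition}\label{npc}
For every profile $j$, the tensor $\w_j$ is a Riemannian metric of nonpositive sectional curvature.
\end{proposition}

\begin{proof}
Indices range over the curves active at a given point. Put
\[
h(\ell)=\frac{2\ell}{\pi(1-j(\ell))},\qquad h_\alpha=h(\ell_\alpha),\qquad k_\alpha=h_\alpha-\frac2\pi\ell_\alpha\ge\frac{2\ell_\alpha^3}{\pi\epsilon^2},
\]
so that $\w_j=\w-\sum d\ell_\alpha^2/h_\alpha$.

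\noindent{\bf Step 1. Positivity.}
By Lemma \ref{green}(2),
\[
\sum_\beta\A^*_{\alpha\beta}/\ell_\beta\le C\epsilon\ell_\alpha^2\le\tfrac12k_\alpha/\ell_\alpha .
\]
Schur's test gives $\pm\A^*\le\frac12\operatorname{diag}(k)$. So $\operatorname{diag}(h)-\A=\operatorname{diag}(k)-\A^*$ is positive definite, and hence so is $\w_j$. Let $\B$ be the inverse of this matrix. Its Neumann series shows that all its entries are nonnegative, and that $\B_{\alpha\alpha}\ge1/k_\alpha$. Also $\B\le2\operatorname{diag}(1/k)$, so the dual metric satisfies
\begin{equation}\label{dual}
|d\phi|_j^2=|d\phi|^2+\sum\B_{\alpha\beta}\langle d\phi,d\ell_\alpha\rangle\langle d\phi,d\ell_\beta\rangle\le|d\phi|^2+2\sum\frac{\langle d\phi,d\ell_\alpha\rangle^2}{k_\alpha}.
\end{equation}

\noindent{\bf Step 2. The Gauss equation.}
By continuity we may work on the dense open set where the set $\mathcal A$ of active curves is locally constant. Let $\Phi$ be a primitive of $h^{-1/2}$. Then $\w_j$ is the metric induced on the graph of $(\Phi(\ell_\alpha))_\alpha$ by the metric $\w-\sum dt_\alpha^2$ of $\T\times\R^{\mathcal A}$. We have $\Hess\Phi(\ell_\alpha)=h_\alpha^{-1/2}H_\alpha$, where
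\[
H_\alpha=\Hess\ell_\alpha-\frac{h'(\ell_\alpha)}{2h_\alpha}\,d\ell_\alpha^2 .
\]
The Gauss equation for this spacelike graph is
\begin{equation}\label{gauss}
-\Rm_j(u,v,v,u)=-\Rm(u,v,v,u)+\sum\B_{\alpha\beta}\,H_\alpha\wedge H_\beta .
\end{equation}
A geodesic $c$ of $\w_j$ has Weil-Petersson acceleration
\begin{equation}\label{accel}
\nabla_{\dot c}\dot c=\sum\B_{\alpha\beta}\,H_\beta(\dot c)\,\nabla\ell_\alpha .
\end{equation}

\noindent{\bf Step 3. Completing the square.}
Put $\Pi_\alpha=H_\alpha+h_\alpha\e_\alpha-\sum_\beta\A_{\alpha\beta}\e_\beta$, so that $H=\Pi-\B^{-1}\e$. We claim that
\begin{equation}\label{Pi}
\Pi_\alpha\ge\ell_\alpha y_\alpha^2+\ell_\alpha^2O_\alpha/C .
\end{equation}
By Lemma \ref{hesslower}, it suffices to check that the remaining coefficient of $x_\alpha^2$ is nonnegative. This coefficient is
\begin{align*}
\frac\ell2-C\ell^4-\frac{\ell^2h'}{2h}+m(k-\A^*_{\alpha\alpha})
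&\ge\frac\ell{1-j}\Bigl(\frac{2m}\pi j-\frac{\ell j'}2\Bigr)-C\ell^4\\
&\ge\Bigl(1-\frac2\pi\Bigr)\ell^{3/2}j-C\ell^4\ \ge0 .
\end{align*}
Since $x_\alpha^2\wedge x_\alpha^2=0$, expanding $H=\Pi-\B^{-1}\e$ gives
\[
\sum\B_{\alpha\beta}H_\alpha\wedge H_\beta=\sum\B_{\alpha\beta}\Pi_\alpha\wedge\Pi_\beta-2\sum\Hess\ell_\alpha\wedge\e_\alpha+\sum\A_{\alpha\beta}\,\e_\alpha\wedge\e_\beta .
\]
The first sum on the right is nonnegative by \eqref{Pi}. Now \eqref{gauss} and Proposition \ref{key} finish the proof.
\end{proof}

\begin{proposition}\label{convex}
Let $\beta$ be a curve that crosses no active curve at any point of an open set $U\subset\T$.
\begin{enumerate}
\item The function $\ell_\beta^{3/2}$ is $\w_j$-convex on $U$. If $\beta$ is nowhere active on $U$, so is $\ell_\beta$.
\item If $j=j_\delta$, then where $\delta<\ell_\beta<\epsilon/4$ we have
\[
\Hess_j\ell_\beta^{3/2}\ge\frac{\epsilon^2}4\bigl(\ell_\beta^{-1/2}y_\beta^2+\ell_\beta^{1/2}O_\beta/C\bigr).
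\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{accel}, with sums over the active curves,
\[
\Hess_j\ell_\beta=\Bigl(\Hess\ell_\beta-\sum_\alpha\A_{\beta\alpha}\e_\alpha\Bigr)+\sum_{\alpha,\alpha'}\A_{\beta\alpha}\B_{\alpha\alpha'}\Pi_{\alpha'} .
\]
Every term of the last sum is nonnegative. If $\beta$ is not active, so is the bracket, by Lemma \ref{hesslower}.

Suppose that $\beta$ is active, and write $\ell=\ell_\beta$. Then $m_\beta\A_{\beta\beta}\le\ell-\frac2\pi\ell^{3/2}+C\ell^4$. By the same lemma, the bracket is at least $-\frac\ell2x^2=-d\ell^2/(2\ell)$. Also $\A_{\beta\beta}\B_{\beta\beta}\ge(1-j)/j$. Therefore
\[
\Hess_j\ell^{3/2}\ge\frac32\sqrt\ell\ \frac{1-j}j\,\Pi_\beta\ge0 .
\]
In case (2) we have $j\le4\ell^2/\epsilon^2\le1/4$, and we apply \eqref{Pi}.
\end{proof}

\section{The completion}\label{completion}

Let $d_\delta$ be the distance of $\w_\delta$ on $\T$. Since $d_0\le d_\delta\le d$, it extends continuously to $\aug$. In this section and the next, $K$ denotes a constant that may depend on the surface and on the point under consideration.

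Given $\xi\in\St_\Gamma$, choose a pants decomposition $P\supseteq\Gamma$ containing every curve of length at most $2\epsilon$ at $\xi$. Then choose a neighborhood $U\subset U_\Gamma$ of $\xi$ on which
\begin{itemize}
\item $\ell_\gamma<\epsilon/4$ for $\gamma\in\Gamma$,
\item every short curve belongs to $P$, and
\item the Fenchel-Nielsen coordinates of $P-\Gamma$ stay in a compact range.
\end{itemize}
For $\gamma\in\Gamma$, choose a curve $\beta_\gamma$ that crosses $\gamma$ and no other curve of $P$. By Proposition \ref{convex}, the following hold for the metric $\w_\delta$ on $U\cap\T$:
\begin{equation}\label{localconvex}
\ell_\alpha^{3/2}\text{ is convex for }\alpha\in P,\qquad\ell_{\beta_\gamma}\text{ is convex where }\ell_\gamma<\delta/2 .
\end{equation}

\begin{proposition}\label{topology}
For each $\delta\ge0$, $d_\delta$ is a complete length metric on $\aug$ that induces the usual topology.
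\end{proposition}

\begin{proof}
It suffices to treat $d_0$. Neighborhoods of $\xi$ are defined by the functions $\ell_\gamma^{3/2}$, $\gamma\in\Gamma$, and by finitely many $\ell_\beta$ with $\beta\notin\Gamma$ disjoint from $\Gamma$. We claim that these functions have bounded $\w_0$-gradient near $\xi$.

We use \eqref{dual}. Let $\beta$ be one of the curves just listed, or a curve of $\Gamma$. An active $\alpha\notin\Gamma$ has $k_\alpha\ge1/K$, so it contributes a bounded term. If $\alpha\in\Gamma$ and $\alpha\ne\beta$, then $\A_{\alpha\beta}\le C\ell_\alpha^2\ell_\beta$ by Lemma \ref{green}(1), and the term is again bounded. If $\alpha=\beta\in\Gamma$, the term is at most $C/\ell_\beta$. This proves the claim.

A path from a small neighborhood of $\xi$ to the complement of a larger one therefore has $\w_0$-length bounded below. So $d_0$ is a metric, with the right topology. Both $d_0$ and $d$ are invariant under $\Mod$, and $\aug/\Mod$ is compact. Hence they are uniformly equivalent, and $(\aug,d_0)$ is the completion of the length space $(\T,d_0)$.
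\end{proof}

We use the fact that a complete length space is CAT(0) if and only if it satisfies the four-point condition, a closed condition on the six distances between four points. The same holds locally \cite[II.1.11, II.3.9]{BH}.

\begin{proposition}\label{cat}
For each $\delta\ge0$, the space $(\aug,d_\delta)$ is $\mathrm{CAT}(0)$.
\end{proposition}

\begin{proof}
First let $\delta>0$, and allow $K$ to depend on $\delta$. By \eqref{dual} we have $\w_\delta\ge\w/K$. The Weil-Petersson covariant derivative of $\w_\delta$ is bounded, because $\nabla\ell_\alpha$ and $\Hess\ell_\alpha$ are bounded for short $\alpha$. So the two Levi-Civita connections differ by a bounded tensor. For $o\in\T$ we have $\Hess d(o,\cdot)^2\ge2\w$. It follows that $d(o,\cdot)^2$ is $\w_\delta$-convex where $d(o,\cdot)<1/K$.

Fix $\xi\in\St_\Gamma$. Take $r>0$ small, and $o\in\T$ with $d(o,\xi)$ much smaller than $r$. We may assume that the Weil-Petersson ball of radius $2r$ about $o$ lies in $U$, and that $\ell_\gamma<\delta/2$ on it for all $\gamma\in\Gamma$. Consider
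\[
E_\lambda=\Bigl\{\zeta\in\T:\ d(o,\zeta)\le r,\ \ \sum_{\gamma\in\Gamma}\ell_{\beta_\gamma}(\zeta)\le\lambda\Bigr\}.
\]
This set is compact, since a bound on $\ell_{\beta_\gamma}$ bounds $1/\ell_\gamma$ and the twist about $\gamma$. It is convex for $\w$, so it is contractible for large $\lambda$. It is locally convex for $\w_\delta$, by \eqref{localconvex} and the preceding paragraph. By Proposition \ref{npc} and the Cartan-Hadamard theorem \cite[II.4.1]{BH}, it is CAT(0) in the length metric induced by $\w_\delta$.

For points of $\T$ close to $\xi$, these length metrics converge to $d_\delta$ as $\lambda\to\infty$. So the four-point condition holds near $\xi$. Thus $(\aug,d_\delta)$ is locally CAT(0). It is complete and simply connected, so it is CAT(0).

On any compact subset of $\T$ we have $\w_\delta=\w_0$ for small $\delta$. Hence $d_\delta\to d_0$ on $\T$, and $d_0$ satisfies the four-point condition as well.
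\end{proof}

Geodesics of $d_0$ may run into the boundary. We shall approximate them by geodesics of $d_\delta$, which do not.

\begin{lemma}\label{interior}
Each $\xi\in\aug$ has a neighborhood $U'$ such that, for every $\delta>0$, the $d_\delta$-geodesic between two points of $U'\cap\T$ lies in $U\cap\T$.
\end{lemma}

\begin{proof}
Let $U'$ be a Weil-Petersson ball about $\xi$. Since $d_0\le d_\delta\le d$, we can take it so small that all these geodesics lie in $U$. The set $U'\cap\T$ is connected, and geodesics depend continuously on their endpoints. The pairs whose geodesic lies in $\T$ form a nonempty open subset of $(U'\cap\T)^2$. We show that it is closed.

Let geodesics $c_i$ in $\T$ converge to a geodesic $c$ with endpoints in $U'\cap\T$. Suppose that $c(t)\in F_\gamma$ for some $t$; then $\gamma\in\Gamma$. Choose $t_-<t<t_+$ with $0<\ell_\gamma(c(t_\pm))<\delta/2$. By \eqref{localconvex}, for large $i$ we have $\ell_\gamma\circ c_i<\delta/2$ on $[t_-,t_+]$, and so $\ell_{\beta_\gamma}\circ c_i$ is convex there. Its values at $t_\pm$ stay bounded, while its value at $t$ tends to infinity. This is impossible.
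\end{proof}

\section{Winding around the boundary}\label{winding}

Keep $\xi\in\St_\Gamma$ and $U$ as above, and fix $\gamma\in\Gamma$. Write $\ell,x,y,O,R$ for the objects attached to $\gamma$. We measure winding around $F_\gamma$ with the $1$-form
\[
\eta=\frac\pi{\ell^2}\langle i\nabla\ell,\cdot\rangle=\frac{\pi y}\ell\qquad\text{on }U\cap\T .
\]
It is invariant under $\Delta_\Gamma$. By Lemma \ref{green}(2),
\begin{equation}\label{etaV}
|\eta(V_\gamma)-1|\le C\ell_\gamma^3,\qquad|\eta(V_\alpha)|\le C\ell_\alpha^3\quad(\alpha\in\Gamma-\{\gamma\}).
\end{equation}

\begin{lemma}\label{deta}
We have $|d\eta|\le C$ with respect to $\w$.
\end{lemma}

\begin{proof}
The form $\eta$ is dual to $-\pi i\nabla(1/\ell)$, and $\w$ is K\"ahler. So it suffices to bound $\Hess(1/\ell)(\mu)+\Hess(1/\ell)(i\mu)$. By \eqref{hess} this equals
\[
-\ell^{-2}\Bigl(2\int\Psi_\gamma|\mu|^2dA-\ell|a(\mu)|^2+R(\mu)+R(i\mu)\Bigr).
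\]
Lemma \ref{fourier} bounds it by $C\w(\mu,\mu)$.
\end{proof}

\subsection{Part one: a single geodesic}

\begin{lemma}\label{single}
Let $c$ be a $\w_\delta$-geodesic segment in $U\cap\T$ along which $\ell>\delta$. Then $\int|\eta(\dot c)|\,dt\le W:=2\pi(3+4\pi/\epsilon)$.
\end{lemma}

\begin{proof}
Put $\rho=\ell^{3/2}$, and let $L=\langle\dot c,i\nabla(\ell^2/2)\rangle=\ell^2y(\dot c)$ be the angular momentum. Then $\eta(\dot c)=\pi L/\rho^2$.

The acceleration \eqref{accel} is orthogonal to $i\nabla\ell$, because twisting about $\gamma$ preserves the lengths of the active curves. By \eqref{hess},
\[
\Hess(\ell^2/2)=\ell\int\Psi_\gamma\,q\,dA+\ell^2|a|^2+\ell R .
\]
The first two terms are invariant under multiplication by $i$, so they vanish on the pair $(\dot c,i\dot c)$. Hence $|\dot L|=\ell\,|R(\dot c,i\dot c)|\le\ell^{21}O(\dot c)$. Proposition \ref{convex}(2) now gives
\begin{equation}\label{ode}
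\ddot\rho\ge\frac{\epsilon^2L^2}{4\rho^3},\qquad|\dot L|\le\rho^2\ddot\rho .
\end{equation}

Let $\rho$ attain its minimum $\rho_0$ at time $t_0$, and put $L_0=L(t_0)$. By symmetry it suffices to bound $\int|L|\rho^{-2}dt$ over $t>t_0$ by $3+4\pi/\epsilon$. On this range $\rho$ and $\dot\rho$ are nonnegative and nondecreasing, so \eqref{ode} gives $|L-L_0|\le\rho^2\dot\rho$.

Where $\rho^2\dot\rho\ge|L_0|/2$, we have $|L|\rho^{-2}\le3\dot\rho$. These times contribute at most $3$.

The other times form an interval starting at $t_0$, on which $|L_0|/2\le|L|\le2|L_0|$. Integrating the first inequality of \eqref{ode} there gives $\dot\rho^2\ge\frac1{16}\epsilon^2L_0^2(\rho_0^{-2}-\rho^{-2})$. So this interval contributes at most
\[
\frac8\epsilon\int_{\rho_0}^\infty\frac{d\rho}{\rho^2\sqrt{\rho_0^{-2}-\rho^{-2}}}=\frac{4\pi}\epsilon .\qedhere
\]
\end{proof}

\subsection{Part two: three geodesics}
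Set $N_0=\lceil3W\rceil+2$. This is an absolute constant. Balls and geodesics now refer to $d_0$, unless stated otherwise.

\begin{proposition}\label{three}
For each $\xi\in\St_\Gamma$, every sufficiently small ball $B=B(\xi,r)$ has the following property. Let $c$ be a concatenation of at most three geodesics in $B$, running from a point $\zeta$ to $\prod_{\alpha\in\Gamma}T_\alpha^{e_\alpha}\zeta$. Then $|e_\alpha|<N_0$ for every $\alpha\in\Gamma$ such that $c$ misses $F_\alpha$.
\end{proposition}

\begin{proof}
Let $\Gamma'$ be the set of $\alpha\in\Gamma$ such that $c$ misses $F_\alpha$. Choose $\gamma\in\Gamma'$ for which $e:=|e_\gamma|$ is largest, and let $\eta$ be the form of $\gamma$. Below, $o(1)$ denotes a quantity that tends to $0$ with $r$, uniformly in $c$.

Move the vertices of $c$ slightly into $\T$, keeping the relation between the endpoints, and join them by $d_\delta$-geodesics. Call the new path $c'$. As $\delta\to0$, the $d_0$-lengths of these geodesics tend to the $d_0$-distances between their endpoints. Since $d_0$ is CAT(0), we can therefore make $c'$ as close to $c$ as we like. We take $\delta$ so small that $\ell_\gamma>\delta$ along $c'$. By Lemmas \ref{interior} and \ref{single}, $c'$ lies in $U\cap\T$ and $|\int_{c'}\eta|\le3W$.

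The Weil-Petersson length of $c'$ is at most its $\w_\delta$-length plus the total variations of the functions $\sqrt{2\pi\min(\ell_\alpha,\epsilon)}$, $\alpha\in P$. By \eqref{localconvex}, each of these functions has at most two intervals of monotonicity on each side of $c'$. So this length is at most $K$.

We close up $c'$ with orbits of the twist flows. Note that $|V_\alpha|\le C\ell_\alpha^{3/2}$, and that these flows preserve a basis of neighborhoods of $\xi$. For $\alpha\in\Gamma-\Gamma'$, the path $c'$ has a point $\zeta_\alpha$ at which $\ell_\alpha$ is as small as we like. Insert there the orbit of $V_\alpha$ from $\zeta_\alpha$ to $T_\alpha^{-e_\alpha}\zeta_\alpha$, and apply $T_\alpha^{-e_\alpha}$ to the rest of the path. If $c'$ is close enough to $c$, then by \eqref{etaV} these insertions change the length and the integral of $\eta$ by less than $r$.

The endpoints now differ by $\prod_{\alpha\in\Gamma'}T_\alpha^{e_\alpha}$. Join them by orbits of the $V_\alpha$, $\alpha\in\Gamma'$. We obtain a loop $c''$ in $\T$, within Weil-Petersson distance $o(1)$ of $\xi$, and of Weil-Petersson length at most $K+e\,o(1)$. By \eqref{etaV},
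\[
\Bigl|\int_{c''}\eta\Bigr|\ge e\,(1-o(1))-3W-o(1).
\]
Cone off $c''$ by Weil-Petersson geodesics from one of its points. This gives a disk in $U\cap\T$. As the curvature is nonpositive, its area is at most the length of $c''$ times the diameter of $c''$, which is $(1+e)\,o(1)$. Stokes' theorem and Lemma \ref{deta} give $e(1-o(1))\le3W+o(1)$. So $e<N_0$ when $r$ is small.
\end{proof}

\subsection{Part three: the local quotient}
Let $\n\ge N_0$. For $\xi\in\St_\Gamma$, let $\Lambda_\xi$ be the group generated by the $T_\gamma^{\n(\gamma)}$, $\gamma\in\Gamma$.

\begin{proposition}\label{local}
If $B$ is a sufficiently small ball about $\xi$, then $B/\Lambda_\xi$, with the distance between orbits, is $\mathrm{CAT}(0)$.
\end{proposition}

\begin{proof}
The ball $B$ is convex and $\Lambda_\xi$-invariant. For $f\in\Lambda_\xi$, let $e_\gamma(f)\in\n(\gamma)\Z$ be the exponent of $T_\gamma$ in $f$. If a path meets $F_\gamma$, we may apply a power of $T_\gamma^{\n(\gamma)}$ to its part after the meeting point. This changes neither its length nor its image in $B/\Lambda_\xi$. We call this operation \emph{turning the path at $F_\gamma$}.

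We first show that the distance between the orbits of $\zeta,\zeta'\in B$ is attained. Suppose that both $[\zeta,f\zeta']$ and $[\zeta,f'\zeta']$ miss $F_\gamma$. Proposition \ref{three} then gives $e_\gamma(f)=e_\gamma(f')$. Call this common value $e_\gamma^*$, and put $e^*_\gamma=0$ if there is no such $f$. Whenever $e_\gamma(f)\ne e^*_\gamma$, the geodesic $[\zeta,f\zeta']$ meets $F_\gamma$. By turning it we can replace $e_\gamma(f)$ by $e_\gamma^*$ without increasing $d_0(\zeta,f\zeta')$. So the element with exponents $e_\gamma^*$ realizes the distance. In particular $B/\Lambda_\xi$ is a geodesic space, and any two of its points are joined by the projection of a geodesic of $B$ of the same length.

Consider a triangle in $B/\Lambda_\xi$ whose sides are such projections. It lifts to a concatenation of three geodesics, from some $\zeta$ to some $f\zeta$. If the lift misses $F_\gamma$, then $e_\gamma(f)=0$ by Proposition \ref{three}. If it meets $F_\gamma$, we make $e_\gamma(f)=0$ by turning. The sides remain geodesics, since their lengths are the distances between the orbits of their endpoints.

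Thus the triangle is the projection of a geodesic triangle of $B$ with the same side lengths. The projection does not increase distances, so the CAT(0) inequality descends to it. Fixing one side and varying the opposite vertex, we obtain the midpoint inequality of Bruhat and Tits, which characterizes CAT(0) spaces \cite[II.1.9]{BH}.
\end{proof}

\section{The main theorem}\label{main}

We use Gromov's developability theorem in the following form \cite[III.$\mathcal G$.2.15]{BH}. Suppose that a connected effective orbifold has locally CAT(0) charts, that its changes of charts are local isometries, and that its underlying length space is complete. Then it is the quotient orbifold of a complete CAT(0) space, locally modeled on the charts, by an effective proper action of a group of isometries.

\begin{proof}[Proof of the theorem]
Write $G=G_\n$, and let $G_\xi$ be the stabilizer of $\xi$ in $G$.

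\noindent{\bf Step 1. The charts.}
For $\xi\in\St_\Gamma$, choose an open ball $B_\xi$ about $\xi$ to which Proposition \ref{local} applies. Take it so small that it is disjoint from its translates by elements of $\Mod$ not fixing $\xi$.

The map $B_\xi/\Lambda_\xi\to\mathcal Q_\Gamma$ is the quotient by the finite group $\Delta_\Gamma/\Lambda_\xi$. A loop around $t_\gamma=0$ represents $T_\gamma^{\pm1}$. So, in the coordinates of Section \ref{facts}, this map is the branched covering $t_\gamma=s_\gamma^{\n(\gamma)}$. The functions $(\mathbf u,(s_\gamma))$ make $B_\xi/\Lambda_\xi$ a complex manifold, in which the boundary is the divisor $\prod s_\gamma=0$. By Riemann's extension theorem, its holomorphic functions are the continuous functions that are holomorphic off the boundary.

\noindent{\bf Step 2. The orbifold.}
Since $\n$ is $G$-invariant, $f\Lambda_\xi f^{-1}=\Lambda_{f\xi}$ for $f\in G$. In particular $\Lambda_\xi$ is normal in $G_\xi$, and the finite group $G_\xi/\Lambda_\xi$ acts effectively on $B_\xi/\Lambda_\xi$. For $\xi'\in B_\xi$, the stabilizer of $\xi'$ in $\Lambda_\xi$ is $\Lambda_{\xi'}$. So the charts $B_\xi/\Lambda_\xi$, with the groups $G_\xi/\Lambda_\xi$, define an orbifold with underlying space $\aug/G$. Its changes of charts are holomorphic local isometries.

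The distance between $G$-orbits is a length metric on $\aug/G$. It is complete, because every Cauchy sequence has a subsequence that lifts to a Cauchy sequence in $\aug$. By Proposition \ref{local} and the developability theorem, the orbifold is $\mathcal Y/\Theta$, where $\mathcal Y$ is a complete CAT(0) complex manifold and $\Theta$ acts effectively and properly.

\noindent{\bf Step 3. The group $\Theta$ is trivial.}
Let $\mathcal Y^\circ\subset\mathcal Y$ be the preimage of $\T/G$. It is the complement of a divisor, so it is connected. It is a Galois covering of the orbifold $\T/G$, with group $\Theta$. Since $\T$ is simply connected, $\mathcal Y^\circ=\T/G'$ and $\Theta=G/G'$ for a normal subgroup $G'$ of $G$.

Let $\gamma$ be any curve, and take $\xi\in\St_{\{\gamma\}}$. A twist orbit close to $\xi$, from $\zeta\in\T$ to $T_\gamma^{\n(\gamma)}\zeta$, is a closed loop in the chart $B_\xi/\Lambda_\xi$. So it lifts to a closed loop in $\mathcal Y^\circ$, and $T_\gamma^{\n(\gamma)}\in G'$. These elements generate $G$, so $\Theta$ is trivial.

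It follows that $\mathcal Y=\aug/G$, and that all the groups $G_\xi/\Lambda_\xi$ are trivial. This proves (1), (2) and (3).

\noindent{\bf Step 4. The quotient.}
Suppose that $\n$ is $\Mod$-invariant. Then $G$ is normal, and $\Mod/G$ acts on $\X_\n$ by biholomorphic isometries. The chart $B_\xi/\Lambda_\xi$ meets only its translates by the finite group $\operatorname{Stab}(\xi)/\Lambda_\xi$, and the action is isometric, so it is properly discontinuous. The quotient is the compact space $\aug/\Mod$.

The holomorphic functions on $B_\xi/\Lambda_\xi$ invariant under $\operatorname{Stab}(\xi)$ are the invariant holomorphic functions on $B_\xi/\Delta_\Gamma\subset\mathcal Q_\Gamma$. So the quotient analytic structure is that of \cite{HK}, where it is identified with $\DM$.
\end{proof}

\section{Consequences, and small exponents}\label{consequences}

\begin{proof}[Proof of the corollary]
The group $\Mod/G_N$ acts properly and cocompactly on the contractible CAT(0) manifold $\X_N$, with quotient $\DM$. This gives (1).

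For (2), take $N\ge N_0$ odd. By \cite[Theorem 1.1]{EF1}, the finite stabilizers of this action inject into a finite quotient of $\Mod/G_N$. The kernel of that quotient acts freely on $\X_N$. The resulting compact complex manifold is aspherical. It is projective because it is finite over $\DM$.

For (3), write $G=G_N$, and let $\mathcal D\subset\X_N$ be the boundary divisor. By the theorem, $\X_N-\mathcal D=\T/G$ is a $K(G,1)$. The components of the smooth locus $\mathcal D^\circ$ of $\mathcal D$ correspond to the $G$-orbits of curves. The singular locus of $\mathcal D$ has real codimension $4$, so removing it from $\X_N$ leaves $H_1$ and $H_2$ zero. The Gysin sequence then gives an isomorphism $H_0(\mathcal D^\circ)\to H_1(G)$ and a surjection $H_1(\mathcal D^\circ)\to H_2(G)$.

The twist $T_\gamma$ acts on $\X_N$ as a biholomorphic isometry of order $N$. Its fixed set is a convex, hence contractible, complex submanifold. This submanifold contains the irreducible component of $\mathcal D$ associated with $\gamma$, so the two coincide. Therefore $H_1(\mathcal D^\circ)$ is generated by small loops around the crossings of $\mathcal D$. It follows that $H_2(G)$ is generated by the tori of commuting pairs $T_\alpha^N,T_\beta^N$, with $\alpha,\beta$ disjoint.

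Let $\widetilde G$ be the group with the stated presentation, and let $\mathcal K$ be the kernel of $\widetilde G\to G$. Conjugation in $\widetilde G$ permutes the generators as $G$ permutes the curves, so $\mathcal K$ is central. Consider the exact sequence
\[
H_2(\widetilde G)\to H_2(G)\to\mathcal K\to H_1(\widetilde G)\to H_1(G)\to0 .
\]
The first map is onto, since the commuting pairs above lift to commuting pairs. The map on $H_1$ is an isomorphism, since both groups are free abelian on the $G$-orbits of curves. So $\mathcal K=0$.
\end{proof}

\begin{proposition}\label{small}
If $g\ge1$ and $N\le5$, then $H_2(\aug/G_N,\Q)\ne0$.
\end{proposition}

\begin{proof}
Choose a multicurve $\Gamma$ that cuts $S-Z$ into a one-holed torus and pairs of pants. The closure of $\St_\Gamma$ is the augmented Teichm\"uller space $\mathbb H\cup\Q\cup\{\infty\}$ of the punctured torus. The $N$th powers of the twists in this torus act on it through the normal closure of $z\mapsto z+N$ in $\mathrm{PSL}_2(\Z)$. The quotient of $\mathrm{PSL}_2(\Z)$ by this subgroup is the $(2,3,N)$ triangle group, which is finite for $N\le5$.

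We thus obtain a continuous map from a compact Riemann surface to $\aug/G_N$. Its composition with the projection to $\DM$ is holomorphic and nonconstant, so it has positive degree with respect to an ample line bundle. The image of the fundamental class is therefore nonzero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHMS} J.~Behrstock, M.~Hagen, A.~Martin and A.~Sisto. A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups. \emph{J. Topol.} 17, 2024.

\bibitem{BlHo} S.~Bleiler and C.~Hodgson. Spherical space forms and Dehn filling. \emph{Topology} 35, 1996.

\bibitem{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{Da} F.~Dahmani. The normal closure of big Dehn twists and plate spinning with rotating families. \emph{Geom. Topol.} 22, 2018.

\bibitem{DHS} F.~Dahmani, M.~Hagen and A.~Sisto. Dehn filling Dehn twists. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 151, 2021.

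\bibitem{EF1} P.~Eyssidieux and L.~Funar. Orbifold K\"ahler groups related to mapping class groups. arXiv:2112.06726.

\bibitem{EF2} P.~Eyssidieux and L.~Funar. Algebro-geometric subgroups of mapping class groups. arXiv:2503.22470.

\bibitem{FM} K.~Fujiwara and J.~Manning. CAT(0) and CAT($-1$) fillings of hyperbolic manifolds. \emph{J. Differential Geom.} 85, 2010.

\bibitem{HV} V.~Hinich and A.~Vaintrob. Augmented Teichm\"uller spaces and orbifolds. \emph{Selecta Math.} 16, 2010.

\bibitem{HK} J.~H. Hubbard and S.~Koch. An analytic construction of the Deligne-Mumford compactification of the moduli space of curves. \emph{J. Differential Geom.} 98, 2014. arXiv:1301.0062.

\bibitem{Iv} N.~V. Ivanov. Fifteen problems about the mapping class groups. arXiv:math/0608325.

\bibitem{KL} M.~Kapovich and B.~Leeb. Actions of discrete groups on nonpositively curved spaces. \emph{Math. Ann.} 306, 1996.

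\bibitem{Lo} E.~Looijenga. Smooth Deligne-Mumford compactifications by means of Prym level structures. \emph{J. Algebraic Geom.} 3, 1994.

\bibitem{Ma} H.~Masur. Extension of the Weil-Petersson metric to the boundary of Teichm\"uller space. \emph{Duke Math. J.} 43, 1976.

\bibitem{Pa} D.~Panov. Complex surfaces with CAT(0) metrics. \emph{Geom. Funct. Anal.} 21, 2011.

\bibitem{Ri} G.~Riera. A formula for the Weil-Petersson product of quadratic differentials. \emph{J. Anal. Math.} 95, 2005.

\bibitem{Tr} A.~Tromba. On a natural algebraic affine connection on the space of almost complex structures and the curvature of Teichm\"uller space with respect to its Weil-Petersson metric. \emph{Manuscripta Math.} 56, 1986.

\bibitem{Wf} M.~Wolf. The Weil-Petersson Hessian of length on Teichm\"uller space. \emph{J. Differential Geom.} 91, 2012. arXiv:0902.0203.

\bibitem{W82} S.~A. Wolpert. The Fenchel-Nielsen deformation. \emph{Ann. of Math.} 115, 1982.

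\bibitem{W86} S.~A. Wolpert. Chern forms and the Riemann tensor for the moduli space of curves. \emph{Invent. Math.} 85, 1986.

\bibitem{W87} S.~A. Wolpert. Geodesic length functions and the Nielsen problem. \emph{J. Differential Geom.} 25, 1987.

\bibitem{W03} S.~A. Wolpert. Geometry of the Weil-Petersson completion of Teichm\"uller space. In \emph{Surveys in Differential Geometry VIII}. International Press, 2003.

\bibitem{W08} S.~A. Wolpert. Behavior of geodesic-length functions on Teichm\"uller space. \emph{J. Differential Geom.} 79, 2008.

\bibitem{Zh} F.~Zheng. Hirzebruch-Kato surfaces, Deligne-Mostow's construction, and new examples of negatively curved compact K\"ahler surfaces. \emph{Comm. Anal. Geom.} 7, 1999.

\end{thebibliography}

\end{document}
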